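# Products of exponentially small sets in the special unitary group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the product of two subsets of $SU(n)$ of Haar measure at least $e^{-cn}$ fills 99% of the group, and that the product of four such sets is the whole group. The exponent has the optimal order. Three sets suffice when their measure is at least $\exp(-cn^{2/3})$, which improves the bound $\exp(-cn^{1/3})$ of Ellis, Kindler, Lifshitz and Minzer in Gowers's problem on product-free sets.

## 1 Introduction

In this note we determine how large subsets of $SU(n)$ must be in order that a bounded number of them always multiply to the whole group. Write $\mu$ for the Haar probability measure and $AB=\{UV:U\in A,\ V\in B\}$. The sets we multiply are Borel, so their products are analytic and hence measurable. The basic obstruction is the set
$$\{U\in SU(n):\ \operatorname{Re}U_{11}>\cos(\pi/r)\}.\tag{1}$$
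Its elements move $e_1$ by an angle smaller than $\pi/r$, so no product of $r$ of them takes $e_1$ to $-e_1$. Its measure is that of a spherical cap of fixed radius, which is at least $e^{-C(r)n}$.

Gowers [G] studied the closely related *product-free* sets, those with $AA\cap A=\emptyset$. He bounded their measure by $n^{-1/3}$ and conjectured that it is exponentially small. The strongest results known to us are due to Ellis, Kindler, Lifshitz and Minzer [EKLM], who proved the bound $\exp(-cn^{1/3})$ and also considered growth and covering. Their method gives $\mu(AB)\ge0.99$ for sets of measure at least $\exp(-c\sqrt n)$. For measure $\exp(-n^{1-\varepsilon})$ it gives a covering by a number of factors which grows as $\varepsilon\to0$. Throughout, $c,C,c_1,\dots$ stand for positive universal constants, and those without a subscript may change from line to line.

Our main result reaches the exponential scale.

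**Theorem 1.** *There is a universal constant $c_0>0$ such that the following holds. Let $n^{2/3}\le k\le c_0n$, and let $A,B\subset SU(n)$ have measure at least $e^{-k}$. Then*
$$\mu(AB)\ \ge\ 1-\exp(-c_0n^2/k^2).$$

The upper end of this range settles the covering problem.

**Theorem 2.** *If $A_1,A_2,A_3,A_4\subset SU(n)$ have measure at least $e^{-cn}$, then*
$$\mu(A_1A_2)\ge0.99\qquad\text{and}\qquad A_1A_2A_3A_4=SU(n),$$
*where $c>0$ is a universal constant.*

By example (1), both assertions are optimal up to the value of $c$, and no larger fixed number of factors would change the order of the exponent. In particular, a set with no solution to $xyz=w$ has exponentially small measure. This is the four-variable form of Gowers's conjecture.

The lower end of the range gives the following.

**Theorem 3.** *If $A_1,A_2,A_3\subset SU(n)$ have measure at least $\exp(-cn^{2/3})$, then $A_1A_2A_3=SU(n)$. Consequently, a product-free set has measure less than $\exp(-cn^{2/3})$. Here $c>0$ is a universal constant.*

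We do not prove Gowers's original conjecture, which asks for $n$ in place of $n^{2/3}$.

These results hold in a range where products are not equidistributed. For instance, the set $\{\operatorname{Re}U_{11}\ge\sqrt{k/n}\}$ has measure $e^{-\Theta(k)}$. The product of two of its random elements has corner entry of order $k/n$, which is atypical once $k\gg\sqrt n$. We must therefore choose carefully the measures that we convolve.

Our scheme resembles that of Buchweitz [B]. He bounds the variance of $\theta\mapsto\mathbb E|X\cdot\theta|$ on the sphere by expanding a double integral in powers of $x\cdot y$. The lowest terms cancel once the measure is in a position that solves an extremal problem. The remaining ones are controlled by reverse Hölder inequalities for linear functionals, which come from log-concavity. Our sets have no convexity, so we choose an extremal problem which itself produces the reverse Hölder inequality. We then pass to cosets of smaller unitary groups until the first term of the expansion is small. In this position the degree-$d$ term is at most $(Ck/d)^{d/2}$, essentially the square root of what hypercontractivity gives.

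Several ideas are borrowed. The final Fourier estimate is that of [G]. Grading representations by degree and coupling with a Gaussian matrix are from [EKLM]. Density increments by restriction appear in Frankl and Rödl [FR] and, for product-free sets of permutations, in Keevash, Lifshitz and Minzer [KLM]. Transportation was used for level inequalities by Eldan [E], and Girish, Sinha, Tal and Wu [GSTW] improved low-degree Fourier bounds by first removing directions of large variance. Our estimate for marginals is modeled on Klartag and Regev [KR]. Caps cause a similar $n^{1/3}$ barrier in their communication problem, which Wang [W] recently passed by another method.

Section 2 contains the Gaussian form of our level inequality, and Section 3 carries it over to $SU(n)$. In Section 4 we introduce the position and study its behavior under restriction. The three theorems are proved in Section 5. The proofs of three auxiliary lemmas are deferred to the Appendix.

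## 2 Conditions for small Hermite coefficients

Let $\gamma$ be the standard Gaussian measure on a Euclidean space, and let $\eta$ have law $\gamma$. We write $|\cdot|$ for the Euclidean norm of a vector or a tensor. The Hermite tensors $H_j(x)=\mathbb E(x+i\eta)^{\otimes j}$ satisfy
$$H_j(x+a)=\operatorname{Sym}\sum_{r=0}^j\binom jr a^{\otimes r}\otimes H_{j-r}(x),\qquad \mathbb EH_j(a+\eta)=a^{\otimes j}.\tag{2}$$
Different degrees are orthogonal, and $\mathbb E\langle S,H_j(\eta)\rangle^2\le j!\,|S|^2$, with equality for symmetric $S$. Dually, any square-integrable random variable $\varphi$ satisfies
$$|\mathbb E\,\varphi H_j(\eta)|^2\le j!\ \mathbb E\varphi^2.\tag{3}$$
We also use hypercontractivity: $\|P\|_t\le(t-1)^{d/2}\|P\|_2$ for $t\ge2$ and polynomials $P$ of degree at most $d$. See [J] for these facts.

**Proposition 4.** *Let $d$ be an integer with $1\le d\le k$. Let $X$ have mean $m$ and density $f$ with respect to $\gamma$. Assume that $\|f\|_{L^4(\gamma)}\le e^k$ and*
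$$\|\langle u,X-m\rangle\|_{2d}\le\beta\sqrt d\,|u|\qquad\text{for all }u.\tag{4}$$
*Then every polynomial $P$ of degree at most $d$ satisfies*
$$|\mathbb EP(X)|^2\le C(\beta)^d\Big(\frac{|m|^2}{d}+\sqrt{\frac kd}\Big)^d\,\|P\|_{L^2(\gamma)}^2.$$

The quantities to be estimated are the double integrals $|\mathbb EH_j(X)|^2=\mathbb E\langle H_j(X),H_j(X')\rangle$, where a prime denotes an independent copy. If $X$ is a standard Gaussian vector plus an independent vector $a$, these equal $\mathbb E\langle a,a'\rangle^j$, and a reverse Hölder inequality applies as in [B]. In general we have such a decomposition without the independence.

**Lemma 5.** *If $X$ has density $f$ with $\|f\|_{L^2(\gamma)}\le e^k$, then on some probability space $X=\xi+a$, where $\xi$ has law $\gamma$ and $\mathbb Ee^{|a|^2/16}\le e^{k/2}$.*

This is a standard consequence of Föllmer's construction, and is proved in Appendix 6.1. For $0<r\le k$, Jensen's inequality and the bound $x^r\le(r/et)^re^{tx}$ then give
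$$\mathbb E\exp\Big(\frac{r|a|^2}{16k}\Big)\le e^{r/2},\qquad \mathbb E|a|^{2r}\le(16k)^r.\tag{5}$$

*Proof of Proposition 4.* Constants in this proof may depend on $\beta$. Suppose first that $m=0$. In this case we use only (4) and $\|f\|_2\le e^k$. Take $X=\xi+a$ as in Lemma 5, fix $r,s\ge0$ with $r+s\le d$, and put $S=\mathbb E\,a^{\otimes r}\otimes H_s(\xi)$. We claim that
$$|S|^2\le C^d(dk)^{(r+s)/2}.\tag{6}$$

Let $Y=a+\eta$ with $\eta$ independent of $(a,\xi)$. By (2), $S=\mathbb E\,H_r(Y)\otimes H_s(\xi)$. Define
$$V(y)=\mathbb E\,\langle H_r(y),a^{\otimes r}\rangle H_s(\xi),$$
and write $V=|V|\,W$ with $|W|\le1$. Pairing the two expressions for $S$ gives
$$|S|^2=\mathbb E\langle V(Y),H_s(\xi)\rangle\le\big(\mathbb E|V(Y)|^2\big)^{1/2}\big(\mathbb E\langle W(Y),H_s(\xi)\rangle^2\big)^{1/2}.\tag{7}$$

We begin with the first factor. Since $Y=X-\xi+\eta$, assumption (4) and the triangle inequality show that for every $u$,
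$$\mathbb E\langle H_r(Y),u^{\otimes r}\rangle^2\le\mathbb E\big|\langle u,Y\rangle+i\langle u,\eta'\rangle\big|^{2r}\le(Cd)^r|u|^{2r}.$$
Hence (3) and (5) yield
$$\mathbb E|V(Y)|^2\le s!\ \mathbb E\langle H_r(Y),a'^{\otimes r}\rangle^2\le C^d\,d^s(dk)^r.$$

For the second factor, note that given $(a,\xi)$ the vector $Y$ has density $e^{\langle a,y\rangle-|a|^2/2}$ with respect to $\gamma$. Apply Hölder's inequality with the conjugate exponents $p=1+d/(16k)$ and $t=1+16k/d$:
$$\mathbb E\langle W(Y),H_s(\xi)\rangle^2\le\big\|e^{\langle a,\eta\rangle-|a|^2/2}\big\|_p\ \big\|\langle W(\eta),H_s(\xi)\rangle\big\|_{2t}^2.$$
The $p$-th power of the first norm is $\mathbb Ee^{p(p-1)|a|^2/2}$, which is at most $e^{d/2}$ by (5). Conditioning on $\eta$ and using hypercontractivity, the square of the second norm is at most $(2t)^ss!\le(Ck)^s$. Substituting in (7) proves (6). By (2),
$$|\mathbb EH_j(X)|\le C^d(dk)^{j/4}\qquad(0\le j\le d).\tag{8}$$

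Now let $m$ be arbitrary. Lemma 5 and (5) give $|m|^2=|\mathbb Ea|^2\le16k$. The density $\tilde f$ of $X-m$ satisfies
$$\int\tilde f^2\,d\gamma=\int f^2e^{-\langle m,x\rangle+|m|^2/2}\,d\gamma\le\|f\|_4^2\,e^{3|m|^2/2}\le e^{26k}.$$
Thus (8) applies to $X-m$, with $13k$ in place of $k$. Put $\kappa=|m|^2/d+\sqrt{k/d}\ge1$. Another application of (2) gives
$$|\mathbb EH_j(X)|^2\le C^d\big(|m|+(dk)^{1/4}\big)^{2j}\le C^d(d\kappa)^j.$$
Expanding $P$ in Hermite tensors, we conclude that
$$|\mathbb EP(X)|^2\le\|P\|_2^2\sum_{j=0}^d\frac{|\mathbb EH_j(X)|^2}{j!}\le C^de^d\kappa^d\,\|P\|_2^2.\qquad\square$$

## 3 The special unitary group

From now on $n\ge3$. We view the complex $n\times n$ matrices as a real Euclidean space, with $\langle M,N\rangle=\operatorname{Re}\operatorname{Tr}MN^*$. Thus $|M|$ is the Hilbert–Schmidt norm.

An irreducible representation of $SU(n)$ is determined by its highest weight, a sequence of integers $w_1\ge\dots\ge w_n$ taken up to an additive constant (see [FH]). Its *level* is
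$$d=\sum_{i=1}^{n-1}(w_i-w_{i+1})\min\{i,n-i\}.$$
Dual representations have the same level. Level zero consists of the trivial representation, and level one of the standard representation and its dual. A function has level $d$ if it is a linear combination of matrix coefficients of representations of level $d$. We write $f=\sum_df_d$ for the resulting orthogonal decomposition in $L^2(\mu)$.

We need two facts, versions of which appear in [EKLM]. They are proved in Appendices 6.2 and 6.3 in the form and range used here.

**Lemma 6 (Dimension).** *Let $1\le t\le n/32$. An irreducible representation of level at least $t$ has dimension at least $(n/t)^t$.*

**Lemma 7 (Lifting).** *A standard Gaussian matrix can be written as $X=\sqrt n\,UQ$, where $U$ and $Q$ are independent functions of $X$ and $U$ has law $\mu$, so that the following hold.*

1. *$\mathbb EQ=\alpha I$ with $c\le\alpha\le C$. For $2\le t\le n$ and every matrix $M$,*
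$$\mathbb E\|Q\|_{\rm op}^t\le C^t,\qquad\|\langle M,Q-\alpha I\rangle\|_t\le C\sqrt{t/n}\,|M|.$$
2. *If $p$ has level $d$, where $1\le d\le n/2$, then there is a polynomial $P$ of degree at most $d$ with $\mathbb E[P(X)\mid U]=p(U)$ and $\|P\|_{L^2(\gamma)}\le C^d\|p\|_2$.*

By Jensen's inequality and hypercontractivity, a function $p$ of level $d\le n/2$ therefore satisfies
$$\|p\|_t\le(Ct)^{d/2}\|p\|_2\qquad(t\ge2).\tag{9}$$
Similarly, since $\mathbb E[X\mid U]=\alpha\sqrt n\,U$, there is a universal constant $\lambda\ge1$ with
$$\int e^{\langle M,\sqrt nU\rangle}\,d\mu(U)\le e^{\lambda|M|^2/4}\qquad\text{for all }M.\tag{10}$$
We keep this $\lambda$ fixed.

**Proposition 8.** *Let $1\le k\le n/2$. Let $f$ be a probability density on $SU(n)$ with $\|f\|_4\le e^k$, and put $m=\int\sqrt n\,Uf(U)\,d\mu$. Assume that*
$$\int e^{\langle M,\sqrt nU-m\rangle}f(U)\,d\mu\le e^{\lambda|M|^2}\qquad\text{for all }M.\tag{11}$$
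*Then for $1\le d\le k$,*
$$\|f_d\|_2^2\le C^d\Big(\frac{|m|^2}d+\sqrt{\frac kd}\Big)^d.\tag{12}$$

*Proof.* Let $U$ have density $f$, let $Q$ be independent of $U$ and distributed as in Lemma 7, and set $X=\sqrt n\,UQ$. The density of $X$ with respect to $\gamma$ is $f(U)$, whose $L^4$ norm is at most $e^k$. The mean of $X$ is $\alpha m$, and
$$\langle M,X-\alpha m\rangle=\langle MQ^*,\sqrt nU-m\rangle+\langle m^*M,Q-\alpha I\rangle.$$
Both terms have $L^{2d}$ norm at most $C\sqrt d\,|M|$. For the first, condition on $Q$, use (11), and then use the bound on $\|Q\|_{\rm op}$. For the second, use Lemma 7 and $\|m\|_{\rm op}\le\sqrt n$.

Thus Proposition 4 applies with a universal $\beta$. Taking for $P$ the lift of $f_d$, we get
$$\|f_d\|_2^4=|\mathbb EP(X)|^2\le C^d\Big(\frac{|m|^2}d+\sqrt{\frac kd}\Big)^d\|f_d\|_2^2.\qquad\square$$

## 4 The tilted position

Every set of positive measure carries a density satisfying (11). We obtain it from the following extremal problem.

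**Definition 9.** For $A\subset SU(n)$ of positive measure, let
$$\Phi(A)=\max_N\Big\{\log\int_Ae^{\langle N,\sqrt nU\rangle}\,d\mu-\lambda|N|^2\Big\}.$$
Fix a maximizer $N$. The *tilted position* of $A$ is the probability density $f$ proportional to $1_A(U)e^{\langle N,\sqrt nU\rangle}$. Its *barycenter* is $m=\int\sqrt n\,Uf\,d\mu$.

By (10), the expression in braces is at most $-\frac34\lambda|N|^2$. Hence the maximum is attained, and
$$\log\mu(A)\le\Phi(A)\le0.$$

**Lemma 10 (Levels).** *Assume that $\Phi(A)\ge-k$, where $1\le k\le n/2$. Then $m=2\lambda N$, $\lambda|N|^2\le2k$, $\|f\|_4\le e^k$, and (12) holds. In particular, $K=|m|^2+\sqrt k$ satisfies $1\le K\le Ck$, and*
$$\|f_d\|_2^2\le(CK)^d\quad(d\ge1),\qquad\|f_d\|_2^2\le(Ck/d)^d\quad(1\le d\le k).\tag{13}$$

*Proof.* The first identity is the first-order condition at $N$. The second assertion follows from $-k\le-\frac34\lambda|N|^2$. The normalizing constant of $f$ is $e^{\Phi(A)+\lambda|N|^2}$, so (10) gives $\|f\|_4\le e^{-\Phi(A)}$. Comparing $N$ with $N+M$, we find
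$$\log\int e^{\langle M,\sqrt nU\rangle}f\,d\mu\le\lambda|N+M|^2-\lambda|N|^2=\langle M,m\rangle+\lambda|M|^2.$$
This is (11), so Proposition 8 yields (12), and with it (13) for $d\le k$. For $d>k$ use $\|f_d\|_2^2\le e^{2k}\le e^{2d}$. $\square$

Inequality (12) is strongest when $|m|^2\le\sqrt k$. The goal of this section is to show that a larger barycenter lets us increase $\Phi$ at the cost of one dimension.

For a unit vector $x\in\mathbb C^n$ choose $R_x\in SU(n)$ with $R_xe_1=x$. Regard $SU(n-1)$ as the stabilizer of $e_1$. Define the *sections* of $A$ and the *marginal* of $f$ by
$$A_{x,y}=\{W\in SU(n-1):R_xWR_y^{-1}\in A\},\qquad F(x,y)=\int_{SU(n-1)}f(R_xWR_y^{-1})\,dW.$$
The marginal does not depend on the choice of $R_x,R_y$. Let $F_d$ be the marginal of $f_d$. Then $F_0=1$, and since $f_1(U)=2\sqrt n\langle m,U\rangle$,
$$L(x,y):=F_1(x,y)=2\sqrt n\,\operatorname{Re}(x^*my).$$
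We measure the error of the linear approximation by
$$\Delta=L^2+|F-1-L|.$$

**Lemma 11 (Marginals).** *In the setting of Lemma 10, let $q\ge2$ and assume that $qK+k\le cn$. Let $(x,y)$ be a random pair of unit vectors. Suppose that one of them is uniform, and that the other has conditional density at most $e^q$ with respect to the uniform probability measure. Then*
$$\mathbb E\,\Delta(x,y)\le C\,\frac{qK+k}n.$$

*Proof.* We first take $x,y$ independent and uniform, and write $\|\cdot\|_2$ for the corresponding norm. Expand $f=\sum_\rho\operatorname{Tr}(N_\rho\,\rho(U))$. The summand indexed by $\rho$ has squared norm $|N_\rho|^2/\dim\rho$.

For $n\ge3$ the spaces of bihomogeneous spherical harmonics on $\mathbb C^n$ are irreducible and pairwise inequivalent under $SU(n)$. Hence the vectors of $\rho$ fixed by $SU(n-1)$ form a space of dimension at most one. The marginal of the summand is therefore either zero or $(\rho(R_y)v)^*N_\rho\,\rho(R_x)v$, where $v$ is a fixed unit vector. By Schur orthogonality these marginals are orthogonal, with squared norms at most $|N_\rho|^2/(\dim\rho)^2$. Lemma 6 now gives, for $1\le d,D\le n/32$,
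$$\|F_d\|_2^2\le(d/n)^d\|f_d\|_2^2,\qquad\sum_{j>D}\|F_j\|_2^2\le(D/n)^De^{2k}.\tag{14}$$

Return to the given law, and let $1\le d\le q$. When one variable is fixed, $F_d$ lifts to a function of level $d$ on $SU(n)$ in the other. Condition on the uniform variable, apply Hölder's inequality with exponent $q/d$, and then apply (9). Together with (13) and (14) this gives
$$\mathbb EF_d^2\le e^d(Cq/d)^d\|F_d\|_2^2\le(CqK/n)^d.$$
Consequently both $\mathbb EL^2$ and $\sum_{2\le d\le q}\mathbb E|F_d|$ are at most $CqK/n$.

For the remaining levels we simply bound the density by $e^q$. With $D=\max\{q,k\}\ge2$,
$$\mathbb E\Big(\sum_{d>q}F_d\Big)^2\le\sum_{q<d\le k}\Big(\frac{Ck}n\Big)^d+\Big(\frac{e^3D}n\Big)^D\le C\Big(\frac{q+k}n\Big)^2.$$
Since $K\ge1$, the lemma follows. $\square$

**Lemma 12 (Sections).** *In the setting of Lemma 10, suppose that $L(x,y)\ge0$ and $\Delta(x,y)\le1/25$. Then $A_{x,y}$ has positive measure, and*
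$$\Phi(A_{x,y})\ge\Phi(A)+\tfrac12L(x,y)-3\Delta(x,y)-4k/n,$$
*where the left-hand side is computed in $SU(n-1)$.*

*Proof.* We have $|F-1|\le1/2$, so the inequality $\log(1+u)\ge u-u^2$ gives $\log F\ge L-3\Delta$. In particular $A_{x,y}$ has positive measure.

Let $N'$ be $\sqrt{n/(n-1)}$ times the lower right $(n-1)\times(n-1)$ block of $R_x^{-1}NR_y$. Since $m=2\lambda N$,
$$\langle N,\sqrt n\,R_xWR_y^{-1}\rangle=\frac L{4\lambda}+\langle N',\sqrt{n-1}\,W\rangle.$$
Using $N'$ as a competitor in Definition 9, we obtain
$$\Phi(A_{x,y})\ge\Phi(A)+\log F-\frac L{4\lambda}+\lambda|N|^2-\lambda|N'|^2.$$
Finally, $\lambda|N'|^2-\lambda|N|^2\le\lambda|N|^2/(n-1)\le4k/n$. $\square$

Three sets have to be restricted in a compatible way. Given unit vectors $x_1,x_2,x_3$, put $x_4=x_1$ and $A_i'=(A_i)_{x_i,x_{i+1}}$. Then
$$I\in A_1'A_2'A_3'\quad\Longrightarrow\quad I\in A_1A_2A_3.\tag{15}$$

**Proposition 13 (Increment).** *There are universal constants $c_1,C_1>0$ with the following property. Let $A_1,A_2,A_3\subset SU(n)$ satisfy $\Phi(A_i)\ge-k_i$, where $1\le k_i\le c_1n$. Denote their barycenters by $m_i$ and put $K_i=|m_i|^2+\sqrt{k_i}$. Let $(i,j,h)$ be any ordering of $(1,2,3)$, and let $\theta>0$ satisfy*
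$$1/n\le\theta^2\le c_1/\max\{K_i,K_j\}.$$
*Then there are $x_1,x_2,x_3$ for which*
$$\begin{aligned}
\Phi(A_i')-\Phi(A_i)&\ge c_1\theta|m_i|-C_1\theta^2K_i-C_1k_i/n,\\
\Phi(A_j')-\Phi(A_j)&\ge-C_1\theta^2K_j-C_1k_j/n,\\
\Phi(A_h')-\Phi(A_h)&\ge-C_1k_h/n.
\end{aligned}$$

*Proof.* We treat the ordering $(1,2,3)$. For any other ordering, the vector common to the sections $A_i'$ and $A_j'$ plays the role of $x_2$.

Choose $x_1,x_3$ independently and uniformly. Given these, choose $x_2$ uniformly from
$$\{y:\ |y|=1,\ \ |x_1^*m_1y|\ge\theta\,|m_1^*x_1|\}.$$
This set has measure at least $(1-\theta^2)^{n-1}\ge e^{-q}$, where $q=2\theta^2n\ge2$. Let $L_i,\Delta_i$ be the functions $L,\Delta$ of $A_i$, evaluated at $(x_i,x_{i+1})$. Lemma 11, applied with this $q$ to the first two pairs and with $q=2$ to the third, gives
$$\mathbb E\Delta_i\le C(\theta^2K_i+k_i/n)\quad(i=1,2),\qquad\mathbb E\Delta_3\le Ck_3/n.\tag{16}$$

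Next we arrange the signs. We have $L_i=\operatorname{Re}\ell_i$, where $\ell_i=2\sqrt n\,x_i^*m_ix_{i+1}$. The variable $|m_1^*x_1|^2$ has mean $|m_1|^2/n$, and its second moment is at most twice the square of its mean. By the Paley–Zygmund inequality, $|\ell_1|\ge\theta|m_1|$ with probability at least $1/8$.

Multiply $x_1,x_2,x_3$ by independent uniform phases. This preserves their joint law and the moduli $|\ell_i|$. It multiplies $(\ell_1,\ell_2,\ell_3)$ by a uniformly distributed triple of phases with product one. The arguments of the $\ell_i$ thus become uniform, subject to having a prescribed sum $\varphi\in[-\pi,\pi]$ modulo $2\pi$. (A vanishing $\ell_i$ may be assigned any initial argument.) With probability $1/900$ the first two arguments are within $\pi/30$ of $\varphi/3$, and then all three lie in $[-2\pi/5,2\pi/5]$. So with probability at least $1/7200$,
$$L_1\ge\cos(2\pi/5)\,\theta|m_1|,\qquad L_2\ge0,\qquad L_3\ge0.$$

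By Markov's inequality, at some point of this event each $\Delta_i$ is at most a universal multiple of its bound in (16). If $c_1$ is small enough, all three are at most $1/25$, and Lemma 12 completes the proof. $\square$

## 5 Products of sets

We apply Proposition 13 until all the barycenters are small, and then count solutions.

*Proof of Theorem 1.* We will fix a small universal $\varepsilon>0$, and then take $c_0$ small in terms of $\varepsilon$. No other constant below depends on these two. Put $l=c_0n^2/k^2$, so that $1\le l\le k$.

Suppose that the conclusion fails, and let $A_1=A$ and $A_2=B$. Then there is a Borel set $A_3$ with $\mu(A_3)\ge e^{-l}$ and $I\notin A_1A_2A_3$. Define
$$\Psi=\Phi(A_1)+\Phi(A_2)+\frac kl\,\Phi(A_3).$$
Initially $\Psi\ge-3k$. As long as this holds, we have $\Phi(A_i)\ge-k_i$ with $k_1=k_2=3k$ and $k_3=3l$, because $\Phi\le0$.

Consider a triple with $\Psi\ge-3k$ in $SU(n')$, where $n/2\le n'\le n$. We claim that if $|m_i|^2\ge\sqrt{k_i}$ for some $i$, then passing to suitable sections increases $\Psi$ by at least $c_1\varepsilon/4$. In both cases below we have $\theta^2\ge\varepsilon^2/(Ck)\ge1/n'$ and $\theta^2\max\{K_i,K_j\}\le2\varepsilon^2$, so Proposition 13 applies.

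*Case 1: $\max\{|m_1|^2,|m_2|^2\}\ge\sqrt{3k}$.* Choose $\{i,j\}=\{1,2\}$ with $|m_i|\ge|m_j|$, and take $\theta=\varepsilon/|m_i|$. Since $K_i,K_j\le2|m_i|^2$, the increase in $\Psi$ is at least
$$c_1\varepsilon-C\varepsilon^2-Ck/n.$$

*Case 2: $|m_1|^2,|m_2|^2<\sqrt{3k}$ and $|m_3|^2\ge\sqrt{3l}$.* Take $i=3$, $j=1$ and $\theta=\varepsilon/\max\{|m_3|,(3k)^{1/4}\}$. Then
$$\theta^2K_1\le2\varepsilon^2,\qquad\theta^2K_3\le2\varepsilon\,\theta|m_3|,\qquad\varepsilon(l/k)^{1/4}\le\theta|m_3|\le\varepsilon.$$
The increase in $\Psi$ is therefore at least
$$\frac kl\,(c_1-2C_1\varepsilon)\,\theta|m_3|-C\varepsilon^2-Ck/n\ \ge\ c_1\varepsilon/2-C\varepsilon^2-Ck/n.$$

The claim follows when $\varepsilon$ and then $c_0$ are small enough. Since $\Psi\le0$, it can be applied at most $12k/(c_1\varepsilon)<n/2$ times. In view of (15), we arrive at a triple in $SU(n')$, with $n'\ge n/2$, such that
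$$I\notin A_1A_2A_3,\qquad\Phi(A_i)\ge-k_i,\qquad|m_i|^2<\sqrt{k_i}\quad(i=1,2,3).$$

Let $f,g,h$ be the tilted positions of these three sets. By Lemma 10 their $L^2$ norms are at most $e^{3k}$, and for $1\le d\le3k$,
$$\|f_d\|_2\|g_d\|_2\le(Ck/d)^{d/2},\qquad\|h_d\|_2\le(C\sqrt l)^{d/2}.$$
Write $\hat f(\rho)=\int f\rho\,d\mu$. As $I\notin A_1A_2A_3$, Plancherel's formula gives
$$0=\iint f(U)g(V)h\big((UV)^{-1}\big)\,d\mu\,d\mu=\sum_\rho\dim\rho\ \operatorname{Tr}\big(\hat f(\rho)\hat g(\rho)\hat h(\rho)\big).$$
The trivial representation contributes $1$. We bound every other trace by the product of the three Hilbert–Schmidt norms. The sum of $\dim\rho\,|\hat f(\rho)|^2$ over level $d$ equals $\|f_d\|_2^2$, so Lemma 6 and the Cauchy–Schwarz inequality give
$$\begin{aligned}
1&\le\sum_{1\le d\le3k}\Big(\frac d{n'}\Big)^{d/2}\|f_d\|_2\|g_d\|_2\|h_d\|_2+\Big(\frac{3k}{n'}\Big)^{3k/2}e^{9k}\\
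&\le\sum_{d\ge1}\Big(\frac{Ck\sqrt l}n\Big)^{d/2}+\Big(\frac{Ck}n\Big)^{3k/2}.
\end{aligned}$$
Here $k\sqrt l/n=\sqrt{c_0}$ and $k/n\le c_0$. For small $c_0$ the right-hand side is less than $1$, a contradiction. $\square$

*Proof of Theorems 2 and 3.* We may assume that $c_0\le1/5$. Note that two sets whose measures sum to more than one multiply to the whole group. If $n<c_0^{-3}$, taking $c$ small makes all the given sets have measure at least $0.99$, and the assertions on products are immediate. So let $n\ge c_0^{-3}$ and $c<c_0$.

Theorem 1 with $k=c_0n$ shows that $A_1A_2$ and $A_3A_4$ have measure at least $1-e^{-5}>0.99$. This proves Theorem 2.

In the setting of Theorem 3, the choice $k=n^{2/3}$ gives $\mu(A_1A_2)+\mu(A_3)>1$, and so $A_1A_2A_3=SU(n)$. Finally, in any dimension a product-free set $A$ satisfies $I\notin AAA^{-1}$, which gives the bound on its measure. $\square$

## 6 Appendix

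### 6.1

*Proof of Lemma 5.* We use the Föllmer drift (see [L]). Assume first that $f$ is bounded away from zero. Let $W$ be a Brownian motion under $\mathbb P$, and write the positive martingale $M_t=\mathbb E[f(W_1)\mid\mathcal F_t]$ as $dM_t=M_t\langle v_t,dW_t\rangle$.

All further expectations are taken under $M_1\mathbb P$. Under this measure $W_1$ has the law of $X$, and $B_t=W_t-\int_0^tv_s\,ds$ is a Brownian motion by Girsanov's theorem. Put $\xi=B_1$, $a=\int_0^1v_t\,dt$ and $T=\int_0^1|v_t|^2dt\ge|a|^2$. Since $\log f(W_1)=\int\langle v,dB\rangle+T/2$,
$$\mathbb E\,f(W_1)^{-1/2}e^{T/8}=\mathbb E\exp\Big(-\frac12\int\langle v,dB\rangle-\frac T8\Big)\le1.$$
By the Cauchy–Schwarz inequality,
$$\mathbb Ee^{T/16}\le\big(\mathbb Ef(W_1)^{1/2}\big)^{1/2}\le\big(\mathbb Ef(W_1)\big)^{1/4}=\|f\|_2^{1/2}.$$

For general $f$, apply this to $(1-\delta)f+\delta$, whose $L^2$ norm is at most that of $f$, and take a weak limit point of the couplings as $\delta\to0$. $\square$

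### 6.2

Normalize a highest weight $w$ by $w_{\lceil n/2\rceil}=0$. Let $r$ be the sum of its positive entries and $-s$ the sum of its negative entries. Its level is then $d=r+s$.

*Proof of Lemma 6.* Suppose first that $d\le n/2$. The vector with $r$ entries equal to $1$, $s$ entries equal to $-1$, and zeros elsewhere is majorized by $w$. Hence it is a weight of the representation, and so are its permutations. Thus
$$\dim\rho\ge\binom nd\ge(n/d)^d.$$
In particular $\dim\rho\ge2^{n/4}$ when $n/4\le d\le n/2$.

The bound $2^{n/4}$ persists for $d>n/2$. Indeed, Weyl's dimension formula is increasing in each gap $w_i-w_{i+1}$. If a nonzero gap has $\min\{i,n-i\}\ge n/4$, compare with the $i$-th fundamental representation. Otherwise decrease the gaps one unit at a time. The level drops by less than $n/4$ at each step, so it visits $[n/4,n/2]$.

It remains to note that $(n/t)^t$ increases on $[1,n/4]$, and is less than $2^{n/4}$ at $t=n/32$. $\square$

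### 6.3

*Proof of Lemma 7.* In the polar decomposition $X=\sqrt n\,V\Sigma$, the matrix $V$ is Haar distributed in $U(n)$ and independent of the positive definite matrix $\Sigma$. Write $V=\omega U$, where $\omega^n=\det V$ and $\arg\omega\in(-\pi/n,\pi/n]$. Then $U,\omega,\Sigma$ are independent, $U$ has law $\mu$, and $\arg\omega$ is uniform. Set $Q=\omega\Sigma$. Its law is invariant under unitary conjugation.

The bound on $\mathbb E\|Q\|_{\rm op}^t$ is the usual estimate for the norm of a Gaussian matrix. The map $X\mapsto(X^*X)^{1/2}$ is $\sqrt2$-Lipschitz in the Hilbert–Schmidt norm [AY], so Gaussian concentration gives
$$\|\langle M,\Sigma-\mathbb E\Sigma\rangle\|_t\le C\sqrt{t/n}\,|M|.$$
The same then holds for $Q$, because $|Q-\Sigma|\le\pi\|\Sigma\|_{\rm op}/\sqrt n$.

Let $\rho$ have level $d\le n/2$, with $w,r,s$ as in Appendix 6.2. For any matrix $M$ put $\tau(M)=M^{\otimes r}\otimes\overline M^{\otimes s}$. Let $v$ be the normalized tensor product containing, for each $i$, exactly $w_i-w_{i+1}$ copies of
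$$e_1\wedge\dots\wedge e_i\quad\text{if }i<\lceil n/2\rceil,\qquad\bar e_{i+1}\wedge\dots\wedge\bar e_n\quad\text{otherwise}.$$
This is a highest weight vector of weight $w$, so it generates a copy of $\rho$. Extend $\rho$ to all matrices by compressing $\tau(M)$ to this copy. The entries of $\rho(M)$ are polynomials of degree $d$, and
$$\|\rho(M)\|_{\rm op}\le\|M\|_{\rm op}^d,\qquad\rho(UMU')=\rho(U)\rho(M)\rho(U')\quad(U,U'\in SU(n)).$$

By Schur's lemma $\mathbb E\rho(Q)=\alpha_\rho I$, where
$$\alpha_\rho=\mathbb E\,\omega^{r-s}\cdot\mathbb E\,v^*\tau(\Sigma)v.$$
The first factor is at least $2/\pi$, since $|r-s|\le n/2$. The quantity $v^*\tau(\Sigma)v$ is a product of principal minors of $\Sigma$ whose sizes sum to $d$. By concavity of the logarithm, a principal submatrix $\Sigma_J$ satisfies $\log\det\Sigma_J\ge\operatorname{Tr}(\log\Sigma)_J$. Conjugation invariance then gives
$$\mathbb E\log\det\Sigma_J\ge\frac{|J|}n\,\mathbb E\log\det\Sigma\ge-C|J|.$$
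The last inequality holds because $|\det X|^2$ is distributed as a product of independent variables $\chi^2_2,\chi^2_4,\dots,\chi^2_{2n}$, so that $\mathbb E\log|\det X|^2\ge\log n!-Cn$. By Jensen's inequality, $\alpha_\rho\ge c^d$. The case of the standard representation completes the proof of the first assertion.

For the second, write $p(U)=\sum_\rho\operatorname{Tr}(N_\rho\,\rho(U))$, the sum being over level $d$, and define
$$P(X)=\sum_\rho\alpha_\rho^{-1}\operatorname{Tr}\big(N_\rho\,\rho(X/\sqrt n)\big).$$
Then $\mathbb E[P(X)\mid U]=p(U)$. Conditioning on $Q$ and using Schur orthogonality,
$$\mathbb E|P(X)|^2=\sum_\rho\frac{\mathbb E|\rho(Q)N_\rho|^2}{\alpha_\rho^2\,\dim\rho}\le c^{-2d}\ \mathbb E\|Q\|_{\rm op}^{2d}\ \|p\|_2^2\le C^d\|p\|_2^2.\qquad\square$$
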